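\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}[section]
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{cor}[thm]{Corollary}
 \newtheorem{prop}[thm]{Proposition}
 \newtheorem{claim}[thm]{Claim}

\renewcommand{\mod}{{\rm Mod}}
\newcommand{\comm}{{\rm Comm}}
\newcommand{\aut}{{\rm Aut}}
\newcommand{\out}{{\rm Out}}
\newcommand{\homeo}{{\rm Homeo}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\call}{\mathcal{L}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Virtual fibers and commensurators of Kodaira fibration groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be the fundamental group of a Kodaira fibration.
We bound by an absolute constant the number of ways, up to commensurability, in which finite index subgroups of $E$ are extensions of a surface group by a surface group.
As a consequence, if the monodromy is injective, then a subgroup of bounded index in the abstract commensurator of $E$ is induced by mapping classes.
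The inequality behind this result also shows that the slopes of Kodaira fibrations are bounded away from $3$.
\end{abstract}

\maketitle


\section{Introduction}

Let $S$ be a connected, compact and orientable surface, with extended mapping class group $\mod^*(S)$.
Ivanov \cite{iva} showed that, for most $S$, isomorphisms between finite index subgroups of $\mod^*(S)$ are conjugations.
Kida and Yamagata \cite{ky-comm}, \cite{ky-cohop} showed that elements of $\mod^*(S)$ also account for all virtual automorphisms, and indeed all virtual injective endomorphisms, of the pure surface braid group $P(S)<\mod^*(S)$, when the genus and the number of strands are at least 2.
These proofs pass through simplicial complexes recording commutation among Dehn twists, and they require a large and explicit supply of twists.
The braid group with two strands is the fundamental group of one particular holomorphic family of curves over a curve.
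The aim of this paper is to obtain rigidity of the same kind for all compact families, with no knowledge of the twists in the monodromy group.

Let $X$ be a connected compact complex surface.
By a {\it regular fibration} of $X$ we mean a holomorphic submersion $f\colon X\to B$ onto a curve, with connected fibers, such that the base and the fibers have genus at least 2.
Two regular fibrations are identified if they have the same fibers.
If $f$ is not holomorphically locally trivial, then it is called a {\it Kodaira fibration}.
The {\it slope} of $X$ is the ratio $K^2/\chi$, where $K$ is the canonical class and $\chi$ is the topological Euler characteristic of $X$.

The obstacle to describing virtual automorphisms of $\pi_1(X)$ is that they may send the fiber subgroup to the fiber subgroup of another fibration of a finite cover.
The examples of Kodaira \cite{kodaira} and Atiyah \cite{atiyah} have two fibrations, and Catanese \cite{catanese} and Salter \cite{salter} asked whether more can occur.
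Johnson \cite{johnson} proved that a given group has only finitely many such structures, but the resulting bounds grow with $\chi$ and thus give no control over a tower of covers.
For topological surface bundles, no bound independent of $\chi$ exists \cite{salter}.
Chen \cite{chen} and Salter-Tshishiku \cite{st} proved that Atiyah-Kodaira manifolds have exactly two fiberings, and Llosa Isenrich and Py \cite{lip} found constraints on Kodaira fibrations with more than two.
Our main theorem is a bound which does not depend on the surface.

\begin{thm}\label{thm-main}
Any connected compact complex surface has at most $N_0=16902$ regular fibrations.
\end{thm}

When the slope is small, an elementary argument gives the optimal bound.

\begin{thm}\label{thm-small}
If a surface of slope $s$ has $k\geq 2$ regular fibrations, then $s(3-s)\leq k/(k-1)$.
In particular, we have $k=2$ if $s<(3+\sqrt{3})/2$.
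\end{thm}

We call a subgroup $\Gamma$ of a group $E$ a {\it virtual fiber} if it is normal in a finite index subgroup $E'$ of $E$ and both $\Gamma$ and $E'/\Gamma$ are fundamental groups of closed orientable surfaces of genus at least 2.

\begin{cor}\label{cor-virtual}
Let $X$ be a surface with a regular fibration.
Then $\pi_1(X)$ has at most $N_0$ commensurability classes of virtual fibers.
It has at most two if the slope of $X$ is less than $(3+\sqrt{3})/2$.
\end{cor}

Let $\comm(E)$ denote the abstract commensurator of $E$, that is, the group of isomorphisms between finite index subgroups of $E$, where two of them are identified if they agree on a finite index subgroup.
Recall that if $\Gamma_0$ is the fundamental group of a closed hyperbolic 2-orbifold, then $\aut(\Gamma_0)$ plays the role of the extended mapping class group of that orbifold with a base point.
Combining Corollary \ref{cor-virtual} with an argument due to Mosher \cite{mosher}, we obtain the following:

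\begin{thm}\label{thm-comm}
Let $f\colon X\to B$ be a Kodaira fibration.
Put $E=\pi_1(X)$, let $\Gamma$ be the fiber subgroup, and let $C<\comm(E)$ be the stabilizer of the commensurability class of $\Gamma$.
Then the following assertions hold:
\begin{enumerate}
\item The index of $C$ in $\comm(E)$ is at most $N_0$.
\item There exist a closed hyperbolic 2-orbifold group $\Gamma_0$ containing $\Gamma$ with finite index and a homomorphism $\rho \colon C\to \aut(\Gamma_0)$ such that any $\alpha \in C$ agrees with $\rho(\alpha)$ on a finite index subgroup of $\Gamma$.
\item If the monodromy of $f$ is injective, then $\rho$ is an isomorphism from $C$ onto the commensurator of $\rho(E)$ in $\aut(\Gamma_0)$.
\end{enumerate}
\end{thm}

Here $E$ is mapped into $C$ by conjugation.
For Kodaira fibrations arising from surface braid groups as in \cite{cp}, we recover the exact form of the theorem of Kida and Yamagata.

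\begin{cor}\label{cor-braid}
Let $S$ be a surface of genus $g\geq 2$ with two boundary components, and let $n\geq 2$.
Let $D_n$ be the group generated by the $n$-th powers of Dehn twists about curves which bound a pair of pants together with $\partial S$.
Then any injective homomorphism from a finite index subgroup of $P(S)/D_n$ into $P(S)/D_n$ is the conjugation by a unique element of $\mod^*(S)/D_n$.
\end{cor}

Our method has a second application.
Liu \cite{liu} proved that the slope of a Kodaira fibration is less than 3, and Catanese and Rollenske \cite{cr} constructed examples of slope $8/3$.
The problem of finding the supremum of slopes is discussed in \cite{cr} and \cite{catanese}.
We show that this supremum is not 3.

\begin{thm}\label{thm-slope}
The slope of any Kodaira fibration is at most $3-1/677$.
\end{thm}

We have not tried to optimize the constants, and we do not decide whether a surface with three Kodaira fibrations exists.
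The next section fixes notation, states the results we quote, and gives an outline of the proofs.


\section{Preliminaries}\label{sec-pre}

\subsection{Notation and terminology}

Let $f\colon X\to B$ be a regular fibration whose fiber $F$ has genus $g$.
We put $L=f^*K_B$ and $V=K-L$, and regard them as classes in $H^2(X, \mathbb{R})$.
We have
\begin{equation}\label{eq-num}
L^2=0,\quad L\cdot V=L\cdot K=\chi>0,\quad V^2=K^2-2\chi=3\sigma,
\end{equation}
where $\sigma$ is the signature of $X$.

We use local holomorphic coordinates $(b, z)$ on $X$ in which $f(b, z)=b$.
Subscripts $b$, $\bar{b}$, $z$ and $\bar{z}$ denote derivatives.
We put
\[dd^c=\frac{i}{2\pi}\partial \bar{\partial},\quad dA=\frac{i}{2\pi}dz\wedge d\bar{z}.\]
For a real $(1, 1)$-form $\omega=\frac{i}{2\pi}\sum \omega_{jk}\,dz^j\wedge d\bar{z}^k$, we write $\omega(v, w)=\sum \omega_{jk}v^j\bar{w}^k$.
A smooth area form $e^{\varphi}dA$ along the fibers is a metric on the relative canonical bundle, and $dd^c\varphi$ is a global form representing $V$.
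We denote by $\omega_B$ the Poincar\'e form on $B$, normalized so that in a coordinate $b$ uniformizing $B$ by the unit disk,
\[\omega_B=\frac{2}{(1-|b|^2)^2}\cdot \frac{i}{2\pi}db\wedge d\bar{b}.\]
It represents $K_B$.

A {\it lift} along a fiber $F$ is a smooth vector field $v=\partial_b+u\partial_z$ defined on $F$.
The Beltrami differential $\bar{\partial}v=u_{\bar{z}}$ on $F$ represents the Kodaira-Spencer class of $\partial_b$.
Two lifts differ by a smooth vector field $w\partial_z$ on $F$.
The Teichm\"uller norm of a Beltrami differential $\mu$ is
\[\Vert \mu \Vert_T=\sup_q\ \Bigl|\int_F\mu q\, dA\Bigr| \Big/ \int_F|q|\, dA,\]
where $q$ runs through all non-zero holomorphic quadratic differentials on $F$.

\subsection{Known results on regular fibrations}

\begin{thm}[\cite{arakelov}]\label{thm-ara}
The class $V$ is nef.
If $f$ is a Kodaira fibration, then $V^2>0$.
\end{thm}

Holomorphic maps from the unit disk into the Teichm\"uller space do not expand the Teichm\"uller metric.
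Applied to the classifying map of $f$, this reads as follows.

\begin{thm}[\cite{royden}]\label{thm-royden}
In a uniformizing coordinate $b$ on $B$, any lift $v$ along the fiber over $b$ satisfies $\Vert \bar{\partial}v\Vert_T\leq (1-|b|^2)^{-1}$.
\end{thm}

\begin{thm}[\cite{kotschick}, see also \cite{hillman}]\label{thm-kot}
Let $X$ be an aspherical compact complex surface.
Let $\Gamma$ be a normal subgroup of $\pi_1(X)$ such that $\Gamma$ and $\pi_1(X)/\Gamma$ are fundamental groups of closed orientable surfaces of genus at least 2.
Then $\Gamma$ is the fiber subgroup of a regular fibration of $X$.
\end{thm}

\begin{lem}\label{lem-pa}
The monodromy group of a Kodaira fibration contains two pseudo-Anosov elements with no invariant lamination in common.
\end{lem}

\begin{proof}
The monodromy group is infinite and irreducible by \cite{shiga}.
It is not virtually cyclic.
Indeed, the signature is computed by a rational cohomology class of degree two pulled back from the monodromy group, and it is non-zero by Theorem \ref{thm-ara}.
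The lemma follows from the classification of subgroups of mapping class groups in \cite{mp}.
\end{proof}

\subsection{Outline}

The Bogomolov-Miyaoka-Yau inequality for $X$ can be written as $V^2\leq L\cdot V$.
The core of the paper is Theorem \ref{thm-ineq}, which replaces $V$ by any class $W$ with $V-W$ effective and $W\cdot F>0$, and improves the inequality by a definite factor.
Without that factor, the inequality is close to that of Miyaoka \cite{miyaoka} for subsheaves of the cotangent bundle.
The use of a Schwarz lemma on the Teichm\"uller space to bound $V^2$ is due to Liu \cite{liu}.

The factor comes from Section \ref{sec-quad}.
We show there that the flat metric of a quadratic differential cannot be close to a negatively curved metric.
In Section \ref{sec-ineq}, we represent $W$ by forms that are almost negatively curved on the fibers, and prove Theorem \ref{thm-ineq}.

In Section \ref{sec-number}, we take for $W$ the average of the classes $L$ of all other regular fibrations.
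If there are many fibrations, then $W^2$ and $L\cdot W$ are on average almost equal, and this contradicts the improved inequality.
This proves Theorem \ref{thm-main}.
Theorems \ref{thm-small} and \ref{thm-slope} are proved in the same section.
Section \ref{sec-comm} deals with commensurators.

\subsection{Proof of Corollary \ref{cor-virtual}}

We assume Theorems \ref{thm-main} and \ref{thm-small}.
Let $\Gamma_1,\ldots, \Gamma_k$ be mutually non-commensurable virtual fibers of $\pi_1(X)$.
There is a finite index subgroup $E'$ such that each $\Gamma_j\cap E'$ is normal in $E'$, and both it and the quotient are surface groups.
The corresponding cover $X'$ is aspherical and has the same slope as $X$.
By Theorem \ref{thm-kot}, it has $k$ regular fibrations, which are distinct because their fiber subgroups are distinct.
The corollary follows by applying the two theorems to $X'$.


\section{Quadratic differentials and negatively curved densities}\label{sec-quad}

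Throughout this section, $F$ is a closed Riemann surface of genus $g\geq 2$.
By a {\it density} on $F$ we mean an area form $m\, dA$ whose coefficient $m$ is measurable, non-negative and locally bounded.
We call it {\it negatively curved} if $m_{z\bar{z}}\geq m^2$ holds in the sense of distributions in any holomorphic chart.
We fix such a density, put
\[d=\int_Fm\, dA,\quad \tau =\frac{d}{2g-2},\]
and assume $0<\tau \leq 1$.

\begin{lem}\label{lem-mean}
Let $u\geq 0$ be a locally bounded measurable function on the disk $\{ |\zeta|<r\}$ with $u_{\zeta \bar{\zeta}}\geq u^2$ as distributions.
If $0$ is a Lebesgue point of $u$, then the mean of $u$ over the disk is at least $u(0)+r^2u(0)^2/2$.
\end{lem}

\begin{proof}
By Jensen's inequality, the hypothesis is inherited by mollifications of $u$ on smaller disks.
We may thus assume that $u$ is smooth.
Let $M(t)$ be the mean of $u$ over the circle of radius $t$.
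Since $u$ is subharmonic, we have $M(t)\geq u(0)$.
The circle mean of $u_{\zeta \bar{\zeta}}$ is $(tM')'/(4t)$, and it is at least $M(t)^2\geq u(0)^2$.
It follows that $M(t)\geq u(0)+t^2u(0)^2$.
Averaging over the disk gives the lemma.
\end{proof}

The next lemma sharpens the Cauchy-Schwarz inequality.

\begin{lem}\label{lem-gap}
For any non-zero holomorphic quadratic differential $q$ on $F$, we have
\[\Bigl(1+\frac{\tau^2}{676}\Bigr)\Bigl(\int_F|q|\, dA\Bigr)^2\leq d\int_F\frac{|q|^2}{m}\, dA.\]
\end{lem}

\begin{proof}
We may assume that the right hand side is finite.
We scale $q$ so that the measure $\nu =|q|\, dA$ has total mass $d$, and put $u=m/|q|$.
Then $\int u\, d\nu =d$.
Define $\delta$ and $\kappa$ by
\[\int \frac{d\nu}{u}=(1+\delta)d,\quad \int |u-1|\, d\nu =\kappa d.\]
We have to show $\delta \geq \tau^2/676$.
Since $\int (u-1)^2u^{-1}\, d\nu =\delta d$, the Cauchy-Schwarz inequality gives $\kappa^2\leq \delta$.
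It therefore suffices to show $\kappa \geq \tau/26$.

We equip $F$ with the singular flat metric of $q$, whose area measure is $\pi \nu$.
Put $r=\sqrt{\tau/6}$, and let $\Omega$ be the set of points at distance at least $r$ from all zeros of $q$.
A zero of order $n$ has cone angle $(n+2)\pi \leq 3n\pi$, and the sum of the orders is $4g-4$.
We thus have
\[\nu(F\setminus \Omega)\leq \frac{3}{2}(4g-4)r^2=\frac{d}{2}.\]
Any $x\in \Omega$ is the center of an isometrically immersed open flat disk of radius $r$.
In its natural coordinate $\zeta$, the coefficient of the density is $u$, so that $u_{\zeta \bar{\zeta}}\geq u^2$.
We apply Lemma \ref{lem-mean} at almost every $x\in \Omega$ and integrate over $\Omega$.
This gives
\begin{equation}\label{eq-mean}
\int up\, d\nu \geq \int_{\Omega}u\, d\nu +\frac{r^2}{2}\int_{\Omega}u^2\, d\nu,
\end{equation}
where $p\nu$ is the measure obtained by spreading the mass at each $x\in \Omega$ uniformly over the disk centered at $x$.
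The straight line flow on the unit tangent bundle is injective and preserves the Liouville measure wherever it is defined.
It follows that $0\leq p\leq 1$ and $\int p\, d\nu =\nu(\Omega)$.
Hence
\[\int up\, d\nu -\int_{\Omega}u\, d\nu =\int (u-1)(p-1_{\Omega})\, d\nu \leq \kappa d.\]
The negative part of $u-1$ has integral $\kappa d/2$, and we have $u^2\geq 1+2(u-1)$.
Therefore
\[\int_{\Omega}u^2\, d\nu \geq \nu(\Omega)-\kappa d\geq \Bigl(\frac{1}{2}-\kappa \Bigr)d.\]
Inequality (\ref{eq-mean}) now implies $\kappa \geq (\tau/12)(1/2-\kappa)$.
We conclude that $\kappa \geq \tau/(24+2\tau)\geq \tau/26$.
\end{proof}

\begin{prop}\label{prop-min}
For any smooth Beltrami differential $\mu$ on $F$, we have
\[\inf_w\int_F|\mu +w_{\bar{z}}|^2m\, dA\leq \Bigl(1+\frac{\tau^2}{676}\Bigr)^{-1}d\,\Vert \mu \Vert_T^2,\]
where $w\partial_z$ runs through all smooth vector fields on $F$.
\end{prop}

\begin{proof}
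Let $I$ denote the infimum.
We may assume $I>0$.
In the Hilbert space of Beltrami differentials that are square integrable with respect to $m\, dA$, let $\mu_0$ be the projection of $\mu$ to the orthogonal complement of all $w_{\bar{z}}$.
The quadratic differential $q=\bar{\mu}_0m$ is non-zero and square integrable, and satisfies $\int qw_{\bar{z}}\, dA=0$ for any $w$.
By Weyl's lemma, $q$ is holomorphic.
In particular, $m>0$ almost everywhere.
We have
\[I=\int_F|\mu_0|^2m\, dA=\int_F\frac{|q|^2}{m}\, dA=\int_F\mu q\, dA.\]
By Lemma \ref{lem-gap},
\[I^2\leq \Vert \mu \Vert_T^2\Bigl(\int_F|q|\, dA\Bigr)^2\leq \Vert \mu \Vert_T^2\Bigl(1+\frac{\tau^2}{676}\Bigr)^{-1}d\, I.\qedhere \]
\end{proof}


\section{Classes below the relative canonical class}\label{sec-ineq}

Throughout this section, we fix a regular fibration $f\colon X\to B$, and use the notation in Section \ref{sec-pre}.
Our aim is to show the following:

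\begin{thm}\label{thm-ineq}
Let $W\in H^2(X, \mathbb{R})$ be a class such that $V-W$ is represented by an effective divisor with real coefficients.
Suppose that $\tau =(L\cdot W)/\chi$ is positive.
Then we have
\[\Bigl(1+\frac{\tau^2}{676}\Bigr)W^2\leq L\cdot W.\]
\end{thm}

\subsection{Horizontal lifts}

Let $\omega$ be a smooth closed real $(1, 1)$-form on $X$ that is positive along the fibers, and write its restriction to the fibers as $e^{\varphi}dA$.
The {\it horizontal lift} $v_0=\partial_b+a\partial_z$ is the lift that is $\omega$-orthogonal to the fiber.
Put $c=\omega(v_0, v_0)$.
We then have
\begin{equation}\label{eq-c}
\omega^2=2ce^{\varphi}dA\wedge \frac{i}{2\pi}db\wedge d\bar{b},\qquad c\leq \omega(v, v)\ \textrm{ for any lift }v.
\end{equation}
The first identity in the next proof is a form of Schumacher's formula \cite{schumacher}.

\begin{lem}\label{lem-lift}
For any fiber $F$ and any lift $v$ along $F$, we have
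\[\int_Fdd^c\varphi(v, v)\, e^{\varphi}dA\leq \int_F|\bar{\partial}v|^2e^{\varphi}dA.\]
\end{lem}

\begin{proof}
Locally we write $\omega =dd^c\Phi$.
We then have
\[e^{\varphi}=\Phi_{z\bar{z}},\quad ae^{\varphi}=-\Phi_{b\bar{z}},\quad c=\Phi_{b\bar{b}}-|a|^2e^{\varphi}.\]
Differentiating the second equation in $z$, we obtain $a_z+a\varphi_z+\varphi_b=0$.
We claim the identities
\[dd^c\varphi(v_0, v_0)=|a_{\bar{z}}|^2+e^{-\varphi}c_{z\bar{z}},\qquad dd^c\varphi(v_0, \partial_z)=-e^{-\varphi}(e^{\varphi}a_{\bar{z}})_z.\]
The second one follows by differentiating $a_z+a\varphi_z+\varphi_b=0$ in $\bar{z}$.
The first one is independent of the choice of the coordinate $z$.
We may thus check it at a point where $a=0$, and hence $a_z=-\varphi_b$.
At that point,
\[c_{z\bar{z}}=e^{\varphi}(\varphi_{b\bar{b}}+|\varphi_b|^2)-e^{\varphi}(|a_z|^2+|a_{\bar{z}}|^2)=e^{\varphi}(\varphi_{b\bar{b}}-|a_{\bar{z}}|^2),\]
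as required.

Write $v=v_0+w\partial_z$.
Integration by parts on $F$ gives
\begin{align*}
\int_Fdd^c\varphi(v_0, v_0)\, e^{\varphi}dA&=\int_F|a_{\bar{z}}|^2e^{\varphi}dA,\\
\int_Fdd^c\varphi(v_0, w\partial_z)\, e^{\varphi}dA&=\int_Fa_{\bar{z}}\,\overline{w_{\bar{z}}}\, e^{\varphi}dA,\\
\int_F\varphi_{z\bar{z}}|w|^2e^{\varphi}dA&=\int_F\bigl(|w_{\bar{z}}|^2-|w_z+\varphi_zw|^2\bigr)e^{\varphi}dA.
\end{align*}
The last equation is the Bochner-Kodaira identity for the tangent bundle of $F$.
The left hand side in the lemma is therefore equal to the integral of $|a_{\bar{z}}+w_{\bar{z}}|^2-|w_z+\varphi_zw|^2$ with respect to $e^{\varphi}dA$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-ineq}}

Let $G=\sum_ja_jD_j$ be an effective divisor representing $V-W$, with $a_j>0$.
Put $d=W\cdot F$.
We have $\tau =d/(2g-2)$, and $\tau \leq 1$ because $G\cdot F\geq 0$.

We fix a Hermitian form $\omega_X$ on $X$, and write its restriction to the fibers as $e^{\varphi_0}dA$.
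We choose a smooth metric on each $\mathcal{O}(D_j)$, with curvature form $\theta_j$, and let $s_j$ be the canonical section.
The form $\omega_0=dd^c\varphi_0-\sum_ja_j\theta_j$ represents $W$.
For $0<\ve \leq 1$, we put $h_{\ve}=\prod_j(|s_j|^2+\ve)^{a_j}$, and consider on each fiber the equation
\[(\omega_0+dd^c\psi)|_F=h_{\ve}e^{\varphi_0+\psi}dA.\]
Since $\int_F\omega_0=d>0$ and $h_{\ve}>0$, it has a unique smooth solution \cite{kw}.
The linearized operator is invertible, so that by the implicit function theorem these solutions form a smooth function $\psi_{\ve}$ on $X$.
We define
\[\omega_{\ve}=\omega_0+dd^c\psi_{\ve},\quad \varphi_{\ve}=\varphi_0+\psi_{\ve}+\log h_{\ve}.\]
The form $\omega_{\ve}$ represents $W$, and restricts to $e^{\varphi_{\ve}}dA$ on the fibers.
The standard inequality $dd^c\log(|s_j|^2+\ve)\geq -|s_j|^2(|s_j|^2+\ve)^{-1}\theta_j$ implies
\begin{equation}\label{eq-curv}
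dd^c\varphi_{\ve}-\omega_{\ve}\geq \sum_j\frac{a_j\ve}{|s_j|^2+\ve}\,\theta_j\geq -\eta_{\ve}\omega_X,
\end{equation}
where $\eta_{\ve}$ is a fixed positive multiple of $\sum_j\ve/(|s_j|^2+\ve)$.
The functions $\eta_{\ve}$ are uniformly bounded, and tend to $0$ outside the support of $G$ as $\ve \to 0$.

\begin{claim}\label{claim-bdd}
The functions $e^{\varphi_{\ve}-\varphi_0}$ on $X$ are bounded uniformly in $\ve$.
\end{claim}

\begin{proof}
On a fiber, inequality (\ref{eq-curv}) reads
\begin{equation}\label{eq-fiber}
(\varphi_{\ve})_{z\bar{z}}\geq e^{\varphi_{\ve}}-\eta_{\ve}e^{\varphi_0}.
\end{equation}
At a point where $\varphi_{\ve}-\varphi_0$ attains its maximum on the fiber, we have $(\varphi_{\ve})_{z\bar{z}}\leq (\varphi_0)_{z\bar{z}}$.
At that point, $e^{\varphi_{\ve}-\varphi_0}$ is therefore at most $\eta_{\ve}+e^{-\varphi_0}(\varphi_0)_{z\bar{z}}$, which is uniformly bounded.
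\end{proof}

Let $c_{\ve}$ be the function $c$ associated with $\omega_{\ve}$.
We define a $2$-form $\beta_{\ve}$ on $B$ by
\[\beta_{\ve}=k_{\ve}(b)\,\frac{i}{2\pi}db\wedge d\bar{b},\qquad k_{\ve}(b)=\int_{F_b}c_{\ve}e^{\varphi_{\ve}}dA,\]
where $F_b$ is the fiber over $b$.
By (\ref{eq-c}), we have $W^2=2\int_B\beta_{\ve}$ for any $\ve$.
Combining (\ref{eq-c}), (\ref{eq-curv}) and Lemma \ref{lem-lift}, we see that any lift $v$ along $F_b$ satisfies
\begin{equation}\label{eq-k}
k_{\ve}(b)\leq \int_{F_b}\bigl(|\bar{\partial}v|^2+\eta_{\ve}\,\omega_X(v, v)\bigr)e^{\varphi_{\ve}}dA.
\end{equation}
Take for $v$ the lift that is $\omega_X$-orthogonal to the fibers.
Claim \ref{claim-bdd} then shows that $\beta_{\ve}$ is bounded above by a multiple of $\omega_B$ independent of $\ve$.

\begin{claim}\label{claim-limit}
Suppose that $F_b$ is not contained in the support of $G$.
Then in a uniformizing coordinate, we have
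\[\limsup_{\ve \to 0}k_{\ve}(b)\leq \Bigl(1+\frac{\tau^2}{676}\Bigr)^{-1}\frac{d}{(1-|b|^2)^2}.\]
\end{claim}

\begin{proof}
Choose a sequence of parameters $\ve$ tending to $0$ and realizing the upper limit.
By Claim \ref{claim-bdd}, after passing to a subsequence, the area forms $e^{\varphi_{\ve}}dA$ on $F_b$ converge in the weak$^*$ topology of $L^{\infty}$ to a density $m\, dA$.
Its total mass is $d$.
In any holomorphic chart, inequality (\ref{eq-fiber}) implies
\[(e^{\varphi_{\ve}})_{z\bar{z}}\geq e^{\varphi_{\ve}}(\varphi_{\ve})_{z\bar{z}}\geq e^{2\varphi_{\ve}}-\eta_{\ve}e^{\varphi_{\ve}+\varphi_0}.\]
The last term tends to $0$ locally in $L^1$ by dominated convergence.
We pair this inequality with a non-negative test function, and use weak lower semicontinuity of weighted $L^2$-norms.
We obtain $m_{z\bar{z}}\geq m^2$, that is, the density is negatively curved.

For any fixed lift $v$ along $F_b$, the right hand side of (\ref{eq-k}) converges to $\int_{F_b}|\bar{\partial}v|^2m\, dA$.
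The claim follows by taking the infimum over $v$, and applying Proposition \ref{prop-min} and Theorem \ref{thm-royden}.
\end{proof}

Only finitely many fibers are excluded in Claim \ref{claim-limit}.
Since the forms $\beta_{\ve}$ are uniformly bounded above, Fatou's lemma applies along any sequence $\ve \to 0$, and gives
\[W^2\leq \Bigl(1+\frac{\tau^2}{676}\Bigr)^{-1}d\int_B\omega_B=\Bigl(1+\frac{\tau^2}{676}\Bigr)^{-1}L\cdot W.\]
Theorem \ref{thm-ineq} is proved.


\section{Slopes and the number of regular fibrations}\label{sec-number}

\begin{proof}[Proof of Theorem \ref{thm-slope}]
Theorem \ref{thm-ineq} with $W=V$ and $\tau =1$ gives $V^2\leq (676/677)\chi$.
By (\ref{eq-num}), we have $K^2=V^2+2\chi \leq (3-1/677)\chi$.
\end{proof}

In the rest of this section, let $f_1,\ldots, f_k$ be distinct regular fibrations of a surface $X$ of slope $s$, with $k\geq 2$.
Let $L_i$ and $V_i$ be the classes associated with $f_i$.
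For $i\neq j$, we put $t_{ij}=(L_i\cdot L_j)/\chi$.
By (\ref{eq-num}) and Theorem \ref{thm-ara}, we have
\[V_i^2=(s-2)\chi \geq 0,\quad V_i\cdot L_j=(1-t_{ij})\chi.\]

\begin{lem}\label{lem-t}
For any distinct $i$ and $j$, the following assertions hold:
\begin{enumerate}
\item The class $V_i-L_j$ is represented by an effective divisor.
\item We have $t_{ij}\geq 3-s$.
\item We have $t_{ij}\geq 1/5$.
\end{enumerate}
\end{lem}

\begin{proof}
The Jacobian $df_i\wedge df_j$ is a holomorphic section of a line bundle with class $K-L_i-L_j=V_i-L_j$.
If it vanished identically, then each of $f_i$ and $f_j$ would be constant on the fibers of the other, and the two fibrations would coincide.
Assertion (i) follows.

Since $V_i$ is nef, we have $0\leq V_i\cdot (V_i-L_j)=(s-3+t_{ij})\chi$.
This is assertion (ii).

Put $t=t_{ij}$ and $W=(V_i+L_j)/2$.
We have $L_i\cdot W=(1+t)\chi/2>0$, and by assertion (ii),
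\[W^2=\frac{s-2t}{4}\,\chi \geq \frac{3-3t}{4}\,\chi.\]
By assertion (i), Theorem \ref{thm-ineq} applies to $f_i$ and $W$, and gives $W^2\leq L_i\cdot W$.
We thus have $3-3t\leq 2+2t$, and assertion (iii) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-small}]
Put $M=L_1+\cdots +L_k$.
We have $K\cdot M=k\chi$, and $M^2\geq k(k-1)(3-s)\chi$ by Lemma \ref{lem-t} (ii).
Since $K^2=s\chi>0$, the Hodge index theorem gives $K^2M^2\leq (K\cdot M)^2$.
It follows that $s(3-s)\leq k/(k-1)$.
If $2\leq s<(3+\sqrt{3})/2$, then $s(3-s)>3/2$, and hence $k=2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
For each $i$, we put
\[W_i=\frac{1}{k-1}\sum_{j\neq i}L_j.\]
By Lemma \ref{lem-t}, the class $V_i-W_i$ is effective, and we have $L_i\cdot W_i\geq \chi/5$ and $W_i^2\geq 0$.
Since $25\cdot 676=16900$, Theorem \ref{thm-ineq} applied to $f_i$ gives
\[\Bigl(1+\frac{1}{16900}\Bigr)W_i^2\leq L_i\cdot W_i.\]
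Let $T>0$ be the sum of $L_i\cdot L_j$ over all ordered pairs of distinct indices.
Each such pair avoids exactly $k-2$ indices, and we have $L_j^2=0$ for any $j$.
Therefore
\[\sum_iW_i^2=\frac{k-2}{(k-1)^2}\,T,\qquad \sum_iL_i\cdot W_i=\frac{1}{k-1}\,T.\]
Summing the above inequalities over $i$, we obtain $(1+1/16900)(k-2)\leq k-1$.
We conclude that $k\leq 16902$.
\end{proof}


\section{Commensurators}\label{sec-comm}

\subsection{Virtual automorphisms preserving the fiber}

Let $f\colon X\to B$ be a Kodaira fibration, with fiber $F$ and monodromy group $H$.
Put $E=\pi_1(X)$ and $\Gamma =\pi_1(F)$.
The action of $E$ on $\Gamma$ by conjugation induces an action on the circle $\partial \Gamma$.
Let $\bar{E}$ be the image of $E$ in $\homeo(\partial \Gamma)$.
It contains $\Gamma$, and we have $\bar{E}/\Gamma =H$.
We define $\calc$ as the group of homeomorphisms of $\partial \Gamma$ that commensurate both $\Gamma$ and $\bar{E}$.

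A pseudo-Anosov element $h\in H$ has invariant laminations $\lambda^{\pm}(h)$, which we regard as $\Gamma$-invariant sets of pairs of points of $\partial \Gamma$.
Let $\call$ be the collection of all these laminations.
The following proposition is a variant for commensurations of a result of Mosher \cite{mosher} on fiber respecting quasi-isometries.
We include a proof, which follows his idea.

\begin{prop}\label{prop-mosher}
The group $\calc$ permutes $\call$.
The kernel $\Gamma_0$ of this action is a closed hyperbolic 2-orbifold group containing $\Gamma$ with finite index.
\end{prop}

\begin{proof}
Let $E^{\circ}<\bar{E}$ be the inverse image of a torsion-free finite index subgroup of $H$.
Pick $\alpha \in \calc$, and put
\[E_1=E^{\circ}\cap \alpha^{-1}E^{\circ}\alpha,\quad E_2=\alpha E_1\alpha^{-1},\quad \Gamma_j=\Gamma \cap E_j.\]
The subgroup $\alpha \Gamma_1\alpha^{-1}$ of $E_2$ is commensurable with $\Gamma$, so that its image in $H$ is finite and hence trivial.
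By symmetry, we have $\alpha \Gamma_1\alpha^{-1}=\Gamma_2$.
It follows that $\alpha$ is induced by a homeomorphism $F_1\to F_2$ between the corresponding finite covers of $F$.
The two covers have the same degree, by comparison of Euler characteristics.

If $h\in H$ is pseudo-Anosov, then some positive power of $h$ is the image of an element $x\in E_1$, and $x$ induces a pseudo-Anosov mapping class of $F_1$.
The element $\alpha x\alpha^{-1}$ then induces a pseudo-Anosov mapping class of $F_2$.
Its image $h'\in H$ is therefore pseudo-Anosov, and we have $\alpha \lambda^{\pm}(h)=\lambda^{\pm}(h')$.
The first assertion follows.
It is clear that $\Gamma <\Gamma_0$.

Fix $h_1, h_2\in H$ as in Lemma \ref{lem-pa}, and fix transverse measures on the four laminations $\lambda^{\pm}(h_1)$, $\lambda^{\pm}(h_2)$.
Their lifts to any finite cover of $F$ are invariant laminations of pseudo-Anosov maps, and are thus uniquely ergodic \cite{flp}.
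If $\alpha \in \Gamma_0$, then the homeomorphism $F_1\to F_2$ consequently multiplies each of the four lifted measures by a scalar.
Any two of the four measured laminations have positive intersection number, and this number takes the same value on $F_1$ and on $F_2$.
The product of any two of the scalars is therefore 1, and all of them are equal to 1.

Let $P$ be the universal cover of $F$, with the singular flat metric determined by the measured laminations $\lambda^{\pm}(h_1)$.
A filling pair of measured laminations determines its flat metric up to isotopy \cite{gm}.
It follows that any $\alpha \in \Gamma_0$ is the boundary map of an isometry of $P$.
The isometry group of $P$ is discrete because $P$ has cone points, and it contains the cocompact group $\Gamma$ with finite index.
The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-comm}]
The group $\comm(E)$ permutes the commensurability classes of virtual fibers of $E$.
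Assertion (i) thus follows from Corollary \ref{cor-virtual}.

Any $\alpha \in C$ restricts to an isomorphism between finite index subgroups of $\Gamma$, and hence induces a homeomorphism of $\partial \Gamma$.
This homeomorphism conjugates the action of $x$ to that of $\alpha(x)$, for any $x$ in the domain of $\alpha$.
We obtain a homomorphism $C\to \calc$.
By Proposition \ref{prop-mosher}, $\calc$ normalizes $\Gamma_0$.
Let $\rho$ be the composite $C\to \calc \to \aut(\Gamma_0)$.
Assertion (ii) follows.

A homeomorphism of $\partial \Gamma$ commuting with a finite index subgroup of $\Gamma$ is the identity, because attracting fixed points are dense.
The map $\calc \to \aut(\Gamma_0)$ is thus injective.
Conversely, any automorphism of $\Gamma_0$ is induced by a homeomorphism of $\partial \Gamma$ commensurating $\Gamma$.
It follows that $\calc$ is identified with the commensurator of $\bar{E}$ in $\aut(\Gamma_0)$.
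If the monodromy is injective, then $E\to \bar{E}$ is an isomorphism, and conjugation by elements of $\calc$ gives an inverse of $C\to \calc$.
Assertion (iii) follows.
\end{proof}

\subsection{Quotients of surface braid groups}

We finally prove Corollary \ref{cor-braid}.
Let $\Sigma$ be a closed Riemann surface of genus $g$, so that $P(S)$ is the fundamental group of the complement of the diagonal in $\Sigma \times \Sigma$.
Put $Q=P(S)/D_n$ and $M=\mod^*(S)/D_n$.
Let $M_0<M$ be the subgroup of index 2 preserving each component of $\partial S$.

The group $Q$ is the orbifold fundamental group of $\Sigma \times \Sigma$ with the diagonal as a singular locus of order $n$.
The first projection exhibits $Q$ as an extension of $\pi_1(\Sigma)$ by the Fuchsian group $\Delta$ of genus $g$ with one cone point of order $n$.
The group $\out(\Delta)$ is the extended mapping class group of $\Sigma$ with one marked point \cite{mh}.
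By the Birman exact sequence \cite{birman}, conjugation therefore identifies $M_0$ with $\aut(\Delta)$.

As in the construction of Kodaira \cite{kodaira}, the group $Q$ has a torsion-free normal subgroup $E$ of finite index, and $E$ is the fundamental group of a smooth branched cover $X$ of $\Sigma \times \Sigma$.
The Stein factorizations of the two projections are Kodaira fibrations of $X$.
The first one has fiber subgroup $\Gamma =E\cap \Delta$, and its monodromy is injective because $Q$ embeds into $\aut(\Delta)$.
Put $e=2g-2$ and $\theta =1-1/n$.
The numbers $K^2$ and $\chi$ of $X$, divided by the degree of the cover, are $2e^2+4\theta e-\theta^2e$ and $e^2+\theta e$, respectively.
The slope of $X$ is therefore
\[2+\frac{\theta(2-\theta)}{e+\theta}\leq 2+\frac{\theta(2-\theta)}{2+\theta}\leq 8-4\sqrt{2}<\frac{3+\sqrt{3}}{2}.\]
By Corollary \ref{cor-virtual}, $E$ has exactly two commensurability classes of virtual fibers.
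They are exchanged by any element of $M\setminus M_0$.

\begin{lem}\label{lem-delta}
For this fibration, we have $\Gamma_0=\Delta$.
\end{lem}

\begin{proof}
Since $Q$ is normal in $\aut(\Delta)$, we have $\aut(\Delta)<\calc$.
For any $\gamma \in \Delta$ and $x\in E$, the commutator of $\gamma$ and $x$ lies in $\Delta \cap E=\Gamma$.
It follows that $\gamma$ fixes each element of $\call$, and thus $\Delta <\Gamma_0$.

Let $\Gamma_0^+$ be the orientation-preserving subgroup of $\Gamma_0$.
It is normalized by $\aut(\Delta)$, and we obtain a homomorphism $\out(\Delta)\to \out(\Gamma_0^+)$ with finite kernel.
The maximal rank of an abelian subgroup of a mapping class group is the complex dimension of the Teichm\"uller space \cite{blm}.
The Teichm\"uller space of $\Gamma_0^+$, which embeds into that of $\Delta$, therefore has the same dimension as the latter.
The signature $(g; n)$ does not occur in the list of proper inclusions of Fuchsian groups with this property \cite{singerman}.
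Hence $\Gamma_0^+=\Delta$.

If $\Gamma_0\neq \Delta$, then $\Gamma_0/\Delta$ would be generated by an orientation-reversing central element of $\out(\Delta)$.
This is impossible because such an element conjugates left Dehn twists to right ones.
\end{proof}

By Theorem \ref{thm-comm} (iii) and Lemma \ref{lem-delta}, conjugation identifies $M_0$ with the subgroup $C$ of $\comm(E)=\comm(Q)$.
This subgroup has index 2, and conjugation thus gives an isomorphism $M\to \comm(Q)$.
In particular, any finite index subgroup of $Q$ has trivial centralizer in $M$.

Let $\Lambda$ be a finite index subgroup of $Q$, and let $h\colon \Lambda \to Q$ be an injective homomorphism.
A subgroup of infinite index in the Poincar\'e duality group $E$ has cohomological dimension less than 4 by \cite{strebel}.
The image of $h$ therefore has finite index in $Q$.
It follows that there is a unique $\gamma \in M$ with $h(x)=\gamma x\gamma^{-1}$ for any $x$ in some finite index normal subgroup $\Lambda_0$ of $\Lambda$.
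For any $y\in \Lambda$, the element $y^{-1}\gamma^{-1}h(y)\gamma$ centralizes $\Lambda_0$, and is thus trivial.
Corollary \ref{cor-braid} is proved.


\end{document}
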